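# A Bulow–Klemperer Theorem for Many Items and Many Bidders

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many extra bidders does a truthful, prior-independent auction need to earn the full optimal revenue from $n$ additive bidders with $m$ independent regular items? We show that the answer is $\Theta(\sqrt{n\min\{n,m\}})$ for $m\ge2$. A deterministic, dominant-strategy, linear-time auction succeeds with $6n$ bidders in total, whatever the number of items. The matching lower bound holds for every dominant-strategy auction, even one that knows the prior, and for every prior-independent Bayesian-truthful auction. For non-identical bidders and irregular values, seven copies of the market suffice for a simple prior-dependent auction. As a by-product, we improve the factor-8 approximation by simple multi-bidder auctions to 4.

## 1. Introduction

### 1.1 Setting

There are $m$ items and $n$ bidders with additive valuations. The values $v_{ij}\ge0$ are independent, with continuous distribution functions $F_{ij}$. An instance is *symmetric* if $F_{ij}=F_j$ for all $i$. It is *regular* if each marginal $F$ has a density $f$, positive on an interval and zero elsewhere, and the virtual value $\varphi(t)=t-(1-F(t))/f(t)$ is nondecreasing on that interval.

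Mechanisms may randomize and must be interim individually rational (IR). A mechanism is *BIC* if truthful bidding is a Bayes–Nash equilibrium. It is *DSIC* if truthful bidding is optimal against all reports of the other bidders. It is *prior-independent* if it does not depend on the distributions. We write $\mathrm{OPT}_n$ for the supremum of expected revenue over BIC mechanisms for the $n$ original bidders.

The *competition complexity* of an auction is the number of extra bidders it needs to earn $\mathrm{OPT}_n$ on every symmetric regular instance.

### 1.2 Previous results

- **One item.** One extra bidder suffices for the second-price auction (Bulow and Klemperer [1]).
- **Separate second-price auctions (VCG).** Eden et al. [2] gave the first bound. The truth is $\Theta(n\log(2+m/n))$ for $n\le m$ and $\Theta(\sqrt{nm})$ for $n\ge m\ge 2$. The upper bounds are due to Beyhaghi and Weinberg [3]. The lower bounds are due to Feldman, Friedler and Rubinstein [4] and Derakhshan et al. [5], and apply only to selling separately.
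- **Approximate revenue.** Cai and Saxena [6] obtain $(1-\varepsilon)\mathrm{OPT}_n$ with $O_\varepsilon(n)$ bidders. The constant diverges as $\varepsilon\to0$.
- **Stronger assumptions.** Beyhaghi, Cai, Feng, Li and Weinberg [7] show that VCG needs $\Theta(n/\alpha)$ extra bidders for $\alpha$-strongly regular items. This diverges in the regular case $\alpha=0$. They also show that grand bundling needs exponentially many bidders in $m$ once $n\ge2$.
- **One original bidder.** Huang [8] recently proved that a second-price auction for the grand bundle with two bidders earns $\mathrm{OPT}_1$.

To our knowledge, no bound independent of $m$ was known for any $n\ge2$, and no growing lower bound was known for general auctions. The authors of [7] ask for a better prior-independent auction for several bidders. They suggest a competition for entry followed by separate sales.

### 1.3 New results

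**Theorem 1.** For all $n$ and $m$ there is a deterministic, prior-independent, DSIC, ex post IR auction for $6n$ bidders that earns at least $\mathrm{OPT}_n$ on every symmetric regular instance. It runs in time $O(nm)$.

**Theorem 2.** Let $m\ge2$, $n\ge20000$ and $N\le n+\sqrt{n\min\{n,m\}}/20000$. There is a symmetric regular instance on which the following $N$-bidder mechanisms all earn strictly less than $\mathrm{OPT}_n$:

- (a) every DSIC mechanism, even if it is randomized and tailored to the instance;
- (b) every prior-independent mechanism that is BIC for all symmetric regular priors.

For $n\ge m$, VCG needs only $O(\sqrt{nm})$ extra bidders [3]. The two theorems therefore settle the problem up to constant factors.

**Corollary.** For $m\ge2$ and $n\ge20000$, the best competition complexity of a truthful prior-independent auction is $\Theta(\sqrt{n\min\{n,m\}})$. This holds whether "truthful" means DSIC or BIC.

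The next two results need neither symmetry nor regularity.

**Theorem 3.** Suppose the $F_{ij}$ have finite means. With seven independent copies of each bidder, a deterministic, DSIC, ex post IR auction earns at least $\mathrm{OPT}_n$. It uses the prior only to compute single-item monopoly prices.

Let $\mathrm{SRev}$ be the optimal revenue from selling the items separately to the original bidders. Let $\mathrm{EVCG}$ be the best total revenue of VCG with entry fees, where each bidder's fee may depend on the other bids.

**Theorem 4.** If the $F_{ij}$ have finite means, then $\mathrm{OPT}_n\le2\,\mathrm{SRev}+2\,\mathrm{EVCG}$.

The better of these two auctions is thus a 4-approximation. The best earlier factor we know of is 8, due to Cai, Devanur and Weinberg [9], following Yao [10].

**Sources of ideas.** Lemma 5 extends Huang's coordinate-replacement argument [8] to surplus above arbitrary item prices, which requires a new one-sided estimate. Entry fees on top of VCG come from [9, 10], and fees set by another bidder from Goldner and Karlin [11]. The markups in Theorem 3 follow Ronen [12]. The hard distribution and the rebate idea in Lemma 7 come from [5]. Lemma 8 adapts the favorite-item argument of [9].

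Integrals without limits are over $t\in(0,\infty)$.

## 2. Bounding optimal revenue by entry fees

In this section all means are finite. Fix one bidder in a BIC mechanism. Let $x(v)\in[0,1]^m$, $\pi(v)$ and $u(v)=v\cdot x(v)-\pi(v)$ be her interim allocation, payment and utility. Extend these to types outside the support by letting such types choose from the closure of the menu.

Then $u$ is convex with subgradient $x$. Hence $x_j$ is nondecreasing in $v_j$, and

$$u(h,v_{-j})-u(\ell,v_{-j})=\int_\ell^h x_j(t,v_{-j})\,dt.\tag{1}$$

Write $F_j$ for her marginals and put $\bar x_j(t)=\mathbb E\,x_j(t,v_{-j})$. For a price vector $p\ge0$, her *surplus* is $s_p(v)=\sum_j(v_j-p_j)^+$.

**Lemma 5.** Let $v'$ be an independent copy of $v$. For every $p\ge0$,

$$\mathbb E\,\pi(v)\le\mathbb E\min\{s_p(v),s_p(v')\}+\sum_j\Big(\mathbb E[\bar x_j(v_j)v_j]-\int_{p_j}^\infty\big[\bar x_jF_j(1-F_j)+(1-F_j)^2\big]dt\Big).$$

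*Proof.* Put $s=s_p$, $g=s-u$ and $\sigma=\operatorname{sgn}(s(v)-s(v'))$. By IR, $\sigma\cdot(u(v)-u(v'))\le u(v)+u(v')$. Therefore

$$\begin{aligned}2\min\{s(v),s(v')\}&=s(v)+s(v')-\sigma\cdot(s(v)-s(v'))\\&\ge g(v)+g(v')-\sigma\cdot(g(v)-g(v')).\end{aligned}\tag{2}$$

Let $z^j=(v_1,\dots,v_j,v'_{j+1},\dots,v'_m)$, so that $g(v)-g(v')=\sum_j(g(z^j)-g(z^{j-1}))$.

Fix $j$. Condition on all other coordinates of $v$ and $v'$, and on the unordered pair $\{v_j,v'_j\}=\{\ell,h\}$, where $\ell<h$. Let $z$ consist of the $m-1$ coordinates shared by $z^j$ and $z^{j-1}$.

The cases $v_j=h$ and $v_j=\ell$ are equally likely. Let $\sigma_+$ and $\sigma_-$ be the corresponding values of $\sigma$. Since $s$ is nondecreasing, $0\le\sigma_+-\sigma_-\le2$. By (1), the conditional expectation of $\sigma\cdot(g(z^j)-g(z^{j-1}))$ is

$$\frac{\sigma_+-\sigma_-}{2}\int_\ell^h\big(\mathbf 1_{t>p_j}-x_j(t,z)\big)dt\ \le\ \int_\ell^h\mathbf 1_{t>p_j}\big(1-x_j(t,z)\big)dt.$$

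The vector $z$ is distributed as $v_{-j}$ and is independent of $\{\ell,h\}$. Also $\Pr[\ell<t<h]=2F_j(t)(1-F_j(t))$. Taking expectations in (2) gives

$$\mathbb E\,g(v)\le\mathbb E\min\{s(v),s(v')\}+\sum_j\int_{p_j}^\infty(1-\bar x_j)F_j(1-F_j)\,dt.$$

To finish, substitute $\pi=v\cdot x-s+g$ and $\mathbb E\,s(v)=\sum_j\int_{p_j}^\infty(1-F_j)\,dt$. ∎

Now give each bidder $i$ a random price vector $p^i$, independent of $(v_i,v_i')$, and put $a_{ij}(t)=\Pr[p^i_j<t]$. Average Lemma 5 over $p^i$ and sum over $i$. The revenue of any BIC mechanism is then at most

$$\mathrm{Fee}+\sum_j(B_j-A_j),\tag{3}$$

where

$$\mathrm{Fee}=\sum_i\mathbb E\min\{s_{p^i}(v_i),s_{p^i}(v_i')\},\qquad A_j=\sum_i\int a_{ij}(1-F_{ij})^2dt,$$

$$B_j=\sum_i\Big(\mathbb E[\bar x_{ij}(v_{ij})v_{ij}]-\int\bar x_{ij}\,a_{ij}F_{ij}(1-F_{ij})\,dt\Big).$$

Only $\mathrm{Fee}$ involves more than one item. Our auction collects this term exactly.

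## 3. The auction

### 3.1 Definition

Take $K+2$ copies of each original bidder. Copies $1,\dots,K$ form the *main market*. The last two copies form the *clearance market*. In a symmetric instance, this is just a fixed labeling of $(K+2)n$ bidders.

The main market is divided into *seats*. Copies 1 and 2 of each original bidder share a seat. Every other main bidder has her own seat.

1. **Prices.** For each seat $S$, let $p^S_j$ be the highest bid on item $j$ by a main bidder outside $S$.
2. **Entry.** In a shared seat, the bidder with the larger surplus $s_{p^S}$ enters and pays the smaller surplus as a fee. Ties go to copy 1. A bidder with her own seat enters for free.
3. **Sales.** The entrant of seat $S$ buys, at price $p^S_j$, every item $j$ on which she bid more than $p^S_j$.
4. **Clearance.** Each unsold item is sold by a second-price auction in the clearance market.

Theorem 1 uses this auction with $K=4$.

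Theorem 3 uses $K=5$ and one change. When copy 3 of bidder $i$ would face price $c$ for item $j$, she instead faces the smallest price $r$ attaining

$$\Pi_{ij}(c)=\max_{r\ge c}\,(r-c)(1-F_{ij}(r)).$$

The maximum exists because $F_{ij}$ is continuous and has finite mean. We call $r-c$ the *markup*.

Both auctions are feasible, since at most one seat can outbid all others on a given item. Each main bidder faces a fee and prices that do not depend on her report, and she receives her best option among these and staying out. Clearance bidders cannot affect which items reach them. So both auctions are DSIC and ex post IR. Step 1 needs only the top three main bids on each item, so the first auction runs in time $O(nm)$.

### 3.2 Reduction to one item

Assume finite means. In (3), let $p^i$ be the price vector of the seat shared by copies 1 and 2 of bidder $i$. The auction's expected entry fees then equal $\mathrm{Fee}$.

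Fix an item $j$ and drop its index from $F_{ij}$, $a_{ij}$, $\bar x_{ij}$ and $\Pi_{ij}$. Put $y(t)=\prod_iF_i(t)$. Then $a_i=y^K/F_i^2$, meaning the product with two factors $F_i$ omitted. Let $G(t)$ be the probability that at least two main bidders value the item above $t$.

**Lemma 6.** Let $\theta=1/4$ in the auction for Theorem 1 and $\theta=2/5$ in the auction for Theorem 3. The expected payment for item $j$, excluding fees and markups, is at least

$$\int G\cdot\big(1-\theta(2y-y^2)\big)\,dt-A_j.$$

*Proof.* Call the main bidder with the highest value for the item the *top bidder*. She is almost surely unique. Let $P$ be her seat's price before any markup. Let $C$ be the second-highest clearance value. The payment $R$ in question is $P$ if the item sells in the main market, and $C$ otherwise.

Since $C$ is independent of the main market,

$$\Pr[R>t]\ge\Pr[P>t]-\Pr[P>t,\text{ unsold in step 3}]\cdot\Pr[C\le t].$$

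We bound the three probabilities on the right.

First, $P>t$ exactly when the main bidders with values above $t$ occupy at least two seats. Hence $\Pr[P>t]=G-\sum_ia_i(1-F_i)^2$.

Second, $C>t$ whenever each of the two clearance copies of the market contains a value above $t$. Hence $\Pr[C\le t]\le1-(1-y)^2=2y-y^2$.

Third, the item is unsold in step 3 only if the top bidder loses a shared seat or faces a markup. By symmetry, for each copy label, the probability that at least two main values exceed $t$ and the top bidder has that label is $G/K$.

Condition on all values for item $j$, and suppose the top bidder shares a seat. Her surplus from item $j$ strictly exceeds her seatmate's. Their surpluses from the other items are exchangeable. So she loses the seat with probability at most $1/2$.

Thus copies 1 and 2 together contribute at most $G/K$ to $\Pr[P>t,\text{ unsold in step 3}]$. In the second auction, copy 3 contributes at most another $G/K$. In both auctions the total is at most $\theta G$. Integrating over $t$ proves the lemma. ∎

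The term $A_j$ appears in both (3) and Lemma 6. It therefore suffices to prove

$$B_j\le\int G\cdot\big(1-\theta(2y-y^2)\big)\,dt+\mathbb E[\text{markups paid on item }j].\tag{4}$$

### 3.3 Proof of Theorem 1

Here $F_i=F$, $y=F^n$ and $a_iF_i=F^{q}$ with $q=4n-1$. Hence $B_j=\sum_i\mathbb E[\bar x_i(v_{ij})\Phi(v_{ij})]$, where on the support

$$\Phi(t)=t-F^q\,\frac{1-F}{f}=(1-F^q)\,t+F^q\varphi(t).$$

*The function $\Phi$ is nondecreasing.* The Stieltjes product rule gives

$$d\Phi=\big[1-F^q-qF^{q-1}(1-F)\big]dt+F^q\,d\varphi.$$

The bracket is the probability that at least two of $q$ draws exceed $t$. Regularity gives $d\varphi\ge0$.

*The function $\Phi$ is nonnegative.* For $\ell<t$ in the support,

$$\varphi(t)\big(F(t)-F(\ell)\big)\ge\int_\ell^t\varphi f=\ell(1-F(\ell))-t(1-F(t))\ge-t(1-F(t)).$$

Letting $\ell$ decrease to the bottom of the support gives $t-F(1-F)/f\ge0$. Since $F^q\le F$, we get $\Phi\ge0$.

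The item is allocated at most once, so these two facts give

$$B_j\le\mathbb E\,\Phi\big(\max_iv_{ij}\big)=\int\big[1-y-F^{4n-1}\cdot nF^{n-1}(1-F)\big]dt.$$

Let $d=1-y-nF^{n-1}(1-F)$, the probability that at least two of $n$ draws exceed $t$. Since $F^{4n-1}\ge y^4$, the last integrand is at most

$$1-y-y^4(1-y-d)=(1-y)^2(1+y+y^2+y^3)+y^4d.\tag{5}$$

Now view the main market as four groups of $n$ bidders. Two values exceed $t$ if at least two groups contain such a value, or if exactly one group does and it contains at least two. Hence

$$G=(1-y)^2(1+2y+3y^2)+4y^3d.\tag{6}$$

Multiply (6) by $1-\theta(2y-y^2)=(4-2y+y^2)/4$, which is at least $3/4$. The second term becomes at least $3y^3d\ge y^4d$. The first term dominates the first term of (5), because

$$(1+2y+3y^2)(4-2y+y^2)-4(1+y+y^2+y^3)=2y+y^2(1-y)(5-3y)\ge0.$$

This proves (4), and hence the theorem for finite means.

*Infinite means.* Condition each bidder's type on the box $Q=[0,T]^m$. The marginals stay independent. The new virtual value is $(1-\lambda)t+\lambda\varphi$, where $\lambda(t)=(F(T)-F(t))/(1-F(t))\in[0,1]$ is nonincreasing. Since $\varphi(t)\le t$, it is nondecreasing, so the conditioned instance is regular.

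Any BIC mechanism $M$ for the original instance can be simulated on the conditioned one. Independently replace each bidder, with probability $\Pr[v\notin Q]$, by a fictitious bidder drawn conditionally on lying outside $Q$. Replaced bidders receive and pay nothing.

The simulation is BIC and IR. It earns $\sum_i\mathbb E[\pi_i(v_i)\mathbf 1_{v_i\in Q}]$, which tends to the revenue of $M$ as $T\to\infty$. Our auction has nonnegative payments, so its revenue on the conditioned instance is at most its original revenue divided by $\Pr[v\in Q]^{6n}$. Apply the finite-mean result and let $T\to\infty$. ∎

### 3.4 Proof of Theorem 3

Let $v\sim F_i$. For any nondecreasing $\bar x:[0,\infty)\to[0,1]$ and any $c\ge0$,

$$\mathbb E[\bar x(v)(v-c)^+]-\int_c^\infty\bar x\,(1-F_i)\,dt\le\Pi_i(c).\tag{7}$$

Indeed, for $\bar x=\mathbf 1_{t>r}$ the left side equals $(r'-c)(1-F_i(r'))$, where $r'=\max\{r,c\}$. Outside a countable set, every such $\bar x$ is a mixture of these threshold functions and the zero function.

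Let $c$ be independent of $v$, with distribution function $a_iF_i=y^5/F_i$. This is the law of the price that copy 3 of bidder $i$ faces before her markup. So $\mathbb E\,\Pi_i(c)$ is the expected markup she pays.

Write $v=\min\{v,c\}+(v-c)^+$ and note that

$$\mathbb E_c\min\{v,c\}\le\Psi(v):=\int_0^v(1-y^5)\,dt.$$

Average (7) over $c$ and sum over $i$. This gives

$$B_j-\mathbb E[\text{markups}]\le\sum_i\mathbb E[\bar x_i(v_{ij})\Psi(v_{ij})]\le\mathbb E\,\Psi\big(\max_iv_{ij}\big)=\int(1-y)(1-y^5)\,dt.$$

At least two of the five main copies of the market contain a value above $t$ with probability $(1-y)^2(1+2y+3y^2+4y^3)$. This is a lower bound on $G$. Inequality (4) now follows from

$$\begin{aligned}&(1+2y+3y^2+4y^3)(5-4y+2y^2)-5(1+y+y^2+y^3+y^4)\\&\qquad=y(1-y^2)+4y^2+8y^3(1-y)^2+y^4\ \ge\ 0.\qquad∎\end{aligned}$$

## 4. The lower bound

In the hard instance, separate sales lose significant revenue only on the rare items that nobody values highly. A BIC mechanism can recover a constant fraction of this loss. We show that the mechanisms of Theorem 2 can recover almost none of it.

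### 4.1 The instance

We may assume $N\ge n$, since a mechanism can ignore added bidders. Set

$$k=\min\{m,\lfloor n/10^4\rfloor\},\qquad\delta=\frac1{4\sqrt{nk}},\qquad L=n\delta,\qquad\rho=(1-\delta)^n.$$

Then $k\ge2$ and $k\ge\min\{n,m\}/20000$. The hypotheses of Theorem 2 give

$$nk\delta^2=\tfrac1{16},\quad L\ge25,\quad k\delta\le\tfrac1{400},\quad\rho\le e^{-L},\quad N\le2n,\quad(N-n)\delta\le\tfrac1{500}.\tag{8}$$

Let $0<\eta\le1/4$. There are $k$ *live* items. Each has $\Pr[v>t]=\delta/t$ for $t\in[\delta,1]$, and its remaining mass $\delta$ is uniform on $[1,1+\eta]$. Call a value above 1 *high*. The virtual value is $0$ below 1 and $2t-1-\eta$ above 1, so this distribution is regular. The other $m-k$ items are uniform on $[0,\eta]$.

Theorem 2 follows from the next two lemmas by taking $\eta$ small.

**Lemma 7.** $\mathrm{OPT}_n\ge k(1-\rho+\rho/400)$.

**Lemma 8.** Every $N$-bidder mechanism of type (a) or (b) earns at most $k(1-\rho+\rho/450)+m\eta$.

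### 4.2 Proof of Lemma 7

Put $\varepsilon=L\rho/2$. By (8), $\varepsilon L<10^{-3}$. Consider the following single-buyer menu over the live items:

- a set $H$ with $|H|\le1$, at price $|H|$;
- a set $H$ with $|H|\ge2$, at price $|H|-\varepsilon/2$;
- a set $H=\{j\}$ together with probability $\varepsilon$ of an *add-on* item $l\ne j$, at price $1+\varepsilon/2$.

The last option gives utility $(v_j-1)+\varepsilon/2+\varepsilon(v_l-1)$. Almost surely the best option is unique and has three properties.

1. *Every high item is in $H$.* Otherwise, buying $H$ together with all high items, with no add-on, is strictly better.
2. *Every item in $H$ has value at least $1-\varepsilon/2$.* For the first two kinds of option, compare with dropping the item. For the third, the utility must be at least $(v_l-1)^+\ge\varepsilon(v_l-1)$.
3. *An add-on has value at least $1/2$.* Otherwise dropping it is better.

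Let $\delta'=\Pr[v\ge1-\varepsilon/2]=\delta/(1-\varepsilon/2)\le(1+\varepsilon)\delta$. For a fixed live item, let $\alpha$ be the probability that it lies in $H$, and $\beta$ the probability that it is the add-on. The three properties give

$$\delta\le\alpha\le\delta',\qquad\beta\le2k\delta\delta'\le3k\delta^2,\qquad\Pr[|H|\ge2]\le\tbinom k2\delta'^2\le0.52\,k(k-1)\delta^2.$$

An add-on is chosen whenever one live item is high, one lies in $(1/2,1-\varepsilon/2)$, and the rest lie below $1/2$. Hence

$$\Pr[\text{add-on}]\ge k(k-1)\,\delta(2\delta-\delta')(1-2\delta)^{k-2}\ge0.98\,k(k-1)\delta^2.$$

By (8), $k(k-1)\delta^2\ge k/(32n)$. So the expected menu price is

$$k\alpha+\tfrac\varepsilon2\big(\Pr[\text{add-on}]-\Pr[|H|\ge2]\big)\ge k\alpha+\frac{\varepsilon k}{160n}.\tag{9}$$

We now turn the menu into an auction. Put $w=(1-(1-\alpha)^n)/(n\alpha)$.

- Each bidder selects an option and pays $w$ times its price.
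- Each item goes to a uniformly random bidder whose set $H$ contains it, if there is one.
- If exactly one bidder requests an item at all, and she requests it as an add-on, she receives it with probability $\varepsilon w/(1-\alpha-\beta)^{n-1}$.

The last number is at most 1. Indeed, $\varepsilon w\le\varepsilon/L=\rho/2$. Also $n(\alpha+\beta-\delta)\le\varepsilon L+3/16\le1/5$, so Bernoulli's inequality gives

$$(1-\alpha-\beta)^{n-1}\ge\rho\Big(1-\frac{n(\alpha+\beta-\delta)}{1-\delta}\Big)\ge\frac\rho2.$$

When the others are truthful, a bidder receives each item of her set $H$ with probability $w$, and her add-on with probability $\varepsilon w$. Her interim menu is therefore the original menu scaled by $w$. So the auction is BIC and IR.

Finally, $w\varepsilon\ge(1-\rho)\varepsilon/(n\delta')\ge0.4\rho$. By (9), the revenue is at least

$$k\big(1-(1-\alpha)^n\big)+\frac{kw\varepsilon}{160}\ge k(1-\rho)+\frac{k\rho}{400}.\qquad∎$$

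### 4.3 Proof of Lemma 8

Let $J_i$ be the set of live items for which no bidder other than $i$ has a high value. This set is independent of $v_i$.

**Step 1: identity (1) holds conditionally on $J_i$.** That is, it holds on the support for bidder $i$'s expected utility and allocation given $J_i$.

For a DSIC mechanism, (1) holds for each fixed $v_{-i}$, and we average.

For a mechanism of type (b), we vary the prior. Given $z\in[\delta/2,\delta]^k$, let live item $j$ be high with probability $z_j$. Keep its conditional laws above and below 1 unchanged.

This prior is regular. Below 1, the density is $\zeta_j/t^2$, where $\zeta_j=\delta(1-z_j)/(1-\delta)\in[z_j,4z_j]$. The virtual value there is $t^2(1-z_j/\zeta_j)$, which is nondecreasing and at most $3/4$. Above 1 it is still $2t-1-\eta\ge3/4$.

Let $c_j$ count the other bidders who are high on item $j$. Given the vector $c$, the law of $v_{-i}$ does not depend on $z$. Fix two types of bidder $i$ that differ in one coordinate. Let $\Delta(c)$ be the difference between the two sides of (1), conditionally on $c$. Since the mechanism is BIC for each of these priors,

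$$\sum_c\Delta(c)\prod_{j=1}^k\binom{N-1}{c_j}z_j^{c_j}(1-z_j)^{N-1-c_j}=0\qquad\text{for all }z\in[\delta/2,\delta]^k.$$

These product Bernstein polynomials are linearly independent, so $\Delta\equiv0$. Since $J_i$ is a function of $c$, the claim follows.

**Step 2: a lower bound on utility.** Condition on $J_i$, and write $u$ and $x$ for bidder $i$'s conditional utility and allocation. Let $v^0$ be the lowest corner of the support. For $j\in J_i$, put

$$\tau_{ij}=\max\big(\{\delta\}\cup\{v_{il}:l\in J_i\setminus\{j\}\}\big).$$

At most one $j\in J_i$ has $v_{ij}>\tau_{ij}$. By Step 1 and $x\ge0$,

$$u(v_i)-u(v^0)\ge\sum_{j\in J_i}\int\mathbf 1\{\tau_{ij}<t<\min(v_{ij},1)\}\,x_j(t,v_{i,-j})\,dt.$$

On $(\delta,1)$ we have $\Pr[v_{ij}>t]=tf(t)$. So the $j$-th term has expectation $\mathbb E[x_j(v_i)\,v_{ij}\mathbf 1\{\tau_{ij}<v_{ij}<1\}]$. Averaged over $J_i$, the term $u(v^0)$ is nonnegative by interim IR.

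Revenue is welfare minus utility. Writing $X_{ij}$ for the ex post allocation, the revenue is therefore at most

$$\mathbb E\sum_{i,j}X_{ij}v_{ij}\big(1-\mathbf 1\{j\in J_i,\ \tau_{ij}<v_{ij}<1\}\big).\tag{10}$$

**Step 3: the contribution of each item.** An item that is not live contributes at most $\eta$ to (10). A live item on which some bidder is high contributes at most $1+\eta$.

Now condition on no bidder being high on live item $j$, an event of probability $(1-\delta)^N$. Then $j\in J_i$ for every $i$, and the item contributes at most 1.

Almost surely, the contribution exceeds $t\in(0,1)$ only if some bidder $i$ and some live item $l\ne j$ satisfy $v_{ij}>t$, $v_{il}>t$ and $l\in J_i$. These three events are conditionally independent. Their probabilities are at most $\delta/t$, $\delta/t$ and $(1-\delta)^{N-1}$. By a union bound and (8), the contribution exceeds $t$ with conditional probability at most

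$$\frac{Nk\delta^2(1-\delta)^{N-1}}{t^2}\le\frac{\rho}{4t^2}.$$

Its conditional expectation is thus at most $\int\min\{1,\rho/(4t^2)\}\,dt=\sqrt\rho<10^{-5}$.

By (8), $(1-\delta)^N\ge\rho(1-1/500)$. Summing over the items, (10) is at most

$$m\eta+k\big[1-(1-\delta)^N(1-10^{-5})\big]\le m\eta+k(1-\rho+\rho/450).\qquad∎$$

**Remark.** If $m\ge n$, then $L\le36$, so $\rho$ is bounded below by an absolute constant. Hence $\Omega(n)$ extra bidders are needed even to earn $(1-\varepsilon_0)\mathrm{OPT}_n$, for a very small absolute constant $\varepsilon_0>0$.

## 5. Proof of Theorem 4

Apply (3) with the VCG prices $p^i_j=\max_{l\ne i}v_{lj}$, taken to be $0$ if $n=1$. Fix an item $j$, drop its index, and put $y=\prod_iF_i$. Now $a_iF_i=y$, so

$$B_j=\sum_i\Big(\mathbb E[\bar x_i(v_{ij})v_{ij}]-\int\bar x_i(1-F_i)\,dt\Big)+\int(1-y)\sum_i\bar x_i(1-F_i)\,dt.$$

The interim rules $\bar x_i$ are monotone and jointly feasible. By Myerson's payment identity [13], the first sum is the revenue of a BIC single-item auction. Monotonicity also gives

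$$\sum_i\bar x_i(t)(1-F_i(t))\le\sum_i\Pr[i\text{ wins }j,\ v_{ij}>t]\le1-y(t).$$

Let $e_i=a_i(1-F_i)$ be the probability that only bidder $i$ has value above $t$, and put $e=\sum_ie_i$. Let $G$ be the probability that at least two of the $n$ bidders do. Then $y+e+G=1$.

For $i\ne l$, the product $e_ie_l$ equals $y$ times the probability that exactly $i$ and $l$ exceed $t$. Also $a_i(1-F_i)^2\ge e_i^2$. Therefore

$$(1-y)^2-\sum_ia_i(1-F_i)^2\le(e+G)^2-\sum_ie_i^2\le2yG+2eG+G^2\le2G.$$

The integral $\int G\,dt$ is the second-price revenue of the item. Writing $\mathrm{VCG}$ for the total over all items, (3) gives

$$\mathrm{OPT}_n\le\mathrm{Fee}+\mathrm{SRev}+2\,\mathrm{VCG}.$$

Now run VCG with entry fee $s_{p^i}(v_i')$, where the seller samples $v_i'$. Bidder $i$ accepts when $s_{p^i}(v_i)\ge s_{p^i}(v'_i)$. By symmetry, the expected fees are at least $\mathrm{Fee}/2$.

Given $p^i$, bidder $i$ accepts with probability at least $1/2$. Her acceptance probability is nondecreasing in $v_{ij}$, so it remains at least $1/2$ given $v_{ij}>p^i_j$. The expected item payments are thus at least $\mathrm{VCG}/2$.

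Some fixed choice of the samples does at least as well as the average, so $2\,\mathrm{EVCG}\ge\mathrm{Fee}+\mathrm{VCG}$. Since $\mathrm{VCG}\le\mathrm{SRev}$, the theorem follows. ∎

## 6. What remains open

The order of growth is now determined, but the constant is not. For $m\ge n$ and large $n$, the number of extra bidders needed lies between $n/20000$ and $5n$. Our proofs also use additivity. We do not know whether $O(n)$ bidders suffice for subadditive valuations.
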